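\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theoremx}{Theorem}
\renewcommand{\thetheoremx}{\Alph{theoremx}}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\bF}{\mathbf F}
\newcommand{\bR}{\mathbf R^+}
\newcommand{\og}{\overline g}
\newcommand{\cL}{\mathcal L}
\newcommand{\fB}{\mathfrak B}

\title{Infinitely many generic singularities of Ricci flow in dimension four}
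\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that generic Ricci flow can have infinitely many singularity models on a single closed four-manifold. On every closed four-manifold with a $\CP^2\#\overline{\CP}{}^2$ summand, we construct infinitely many $C^0$-open sets of metrics whose flows behave as follows at the first singular time.
\begin{enumerate}
\item On each open set, the tangent flow is one asymptotically conical K\"ahler orbifold shrinker. These shrinkers are pairwise distinct, and they are simply connected as orbifolds.
\item The singularities are of Type II. At the curvature scale they are modeled on Ricci-flat ALE rational homology balls, whose fundamental groups have unbounded order.
\item The curvature blows up like $(T-t)^{-\alpha+o(1)}$, and the exponents $\alpha$ which occur are dense in an interval.
\end{enumerate}
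This disproves the finiteness part of the generic canonical neighborhood conjecture stated by Kim and Ozuch. The result follows from a general criterion for an orbifold shrinker to attract an open set of smooth Ricci flows.
\end{abstract}

\maketitle

\section{Introduction}

The singularities of three-dimensional Ricci flow are described by a short list of models. In dimension four no such list is available for arbitrary initial data. The hope, which goes back to Cao, Hamilton and Ilmanen \cite{CHI04}, is to recover one by discarding the models that disappear under perturbation. Call a model \emph{generic} if it occurs for a nonempty open set of metrics on a closed manifold. Kim and Ozuch \cite{KO26} proved that the blowdown soliton of Feldman, Ilmanen and Knopf \cite{FIK03} is generic in a strong local sense; an open set of such flows was also constructed by Shin \cite{Shin26}. Up to quotients, the other nonflat shrinkers expected in \cite{KO26} to be generic are $S^4$, $S^3\times\RR$ and $S^2\times\RR^2$.

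In this article, we prove that there are infinitely many generic models, already on $\CP^2\#\overline{\CP}{}^2$. They are not produced by taking quotients of finitely many.

The new singularities have two scales. At the parabolic scale one sees a K\"ahler shrinker with two orbifold points, locally close to the blowdown soliton. At each orbifold point sits a much smaller Ricci-flat bubble, which is K\"ahler for the \emph{opposite} orientation. With this orientation, the curvature of the shrinker makes the bubble contract faster than the shrinker itself.

\subsection{Background and motivation}

\subsubsection{Generic Ricci flow}

Following \cite{NO25a}, Kim and Ozuch state a conjecture in two parts \cite[Conjecture 1.1]{KO26}. The first says that, for an open dense set of initial metrics, all regions of large curvature resemble stable shrinking or steady solitons. The second says that such solitons are few. Our results concern the second part.

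Bamler's theory \cite{Bam20} allows four-dimensional tangent flows to be orbifolds. This does not happen for K\"ahler-Ricci flow on compact surfaces, whose finite time singularities are of Type I \cite{CCHZ26}. Appleton \cite{App23} found Eguchi--Hanson singularities in a class of noncompact $U(2)$-invariant flows.

\subsubsection{Orbifold points and bubbles}

Biquard \cite{Biq13} discovered that the selfdual curvature at an orbifold point obstructs Einstein desingularizations. Building on this and on Brendle--Kapouleas \cite{BK17}, Deruelle and Ozuch \cite{DO24} interpreted the obstruction as the velocity of the bubble along Ricci flow. They defined a notion of stability for orbifold points of solitons, and constructed ancient and immortal flows near Einstein orbifolds. The exponent \eqref{eq:alpha} below is the one predicted by their analysis.

For the complex orientation, orbifold points of K\"ahler shrinkers are unstable \cite[Proposition 15]{NO25b}. We avoid this by reversing the orientation, and by using bubbles that have no deformation in the unstable direction.

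\subsubsection{Wahl spaces}\label{sss:wahl}

Let $n\ge3$, let $a$ be prime to $n$, and let $\Gamma_{n,a}=\frac1{n^2}(1,na-1)\subset U(2)$. Let $\widetilde Y$ be the Gibbons--Hawking ALE space whose centers form a regular $n$-gon. It has a free quotient $Y_{n,a}=\widetilde Y/\ZZ_n$ asymptotic to $\CC^2/\Gamma_{n,a}$, diffeomorphic to the smoothing of this singularity found by Wahl \cite{Wah81}. We call $Y_{n,a}$ a \emph{Wahl space of order $n$}, and scale it so that $\max|\Rm|=1$. We use the following facts from \cite{Suv12} and \cite[Theorem A]{Wri12}.
\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} $Y_{n,a}$ is Ricci-flat, anti-selfdual and ALE of order $4$. It is a rational homology ball, diffeomorphic to $\{uv=w^n-1\}/\ZZ_n$, where $\ZZ_n$ acts with weights $(1,-1,a)$.
\item\label{W2} On $\widetilde Y$, the bundle $\Lambda^+$ has a parallel orthonormal frame $\omega_1,\omega_2,\omega_3$. The deck group acts on it by the rotations of order $n$ about $\omega_1$. The form $\omega_1$ is exact, because the centers lie in a plane orthogonal to this axis.
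\item\label{W3} A Ricci-flat anti-selfdual ALE manifold with $b_2=0$ and group at infinity of order $n^2$ is homothetic to a Wahl space of order $n$.
\end{enumerate}
Wahl spaces are covered by hyperk\"ahler manifolds, so they are linearly stable steady solitons \cite{DWW05}.

\subsection{Statement of the main results}

All orbifolds below are connected, four-dimensional, and have finitely many singular points. Convergence to an orbifold means pointed Gromov--Hausdorff convergence which is smooth away from the singular points. A set of smooth metrics is \emph{$C^0$-open} if it is open for the topology of uniform convergence.

\subsubsection{Infinitely many generic models}

Call a pair of integers $p>q\ge4$ \emph{admissible} if $p$ and $q$ are coprime and neither is divisible by $3$. For $p/q$ close to $1$, set
\[
D=3pq-p^2-q^2,\qquad Z_{p,q}=\text{the total space of }\mathcal O(-D)\to\mathbb P(p^2,q^2).
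\]
This orbifold has trivial orbifold fundamental group. Its two singular points have groups of orders $p^2$ and $q^2$.

\begin{theoremx}\label{thm:A}
There is $s_0>1$ such that, for every admissible pair with $p/q<s_0$, the orbifold $Z_{p,q}$ carries an asymptotically conical shrinking K\"ahler-Ricci soliton $\og$ with the following property. Let $N$ be the connected sum of $\CP^2\#\overline{\CP}{}^2$ with any closed four-manifold. Then there is a nonempty $C^0$-open set $\mathcal U_{p,q}$ of metrics on $N$ whose Ricci flows have a finite first singular time $T$ and satisfy the following as $t\nearrow T$.
\begin{enumerate}
\item \emph{Tangent flow.} The manifolds $(N,(T-t)^{-1}g(t))$, pointed at a maximum of the curvature, converge to $(Z_{p,q},\og)$.
\item \emph{Bubbles.} The blowup limits at the curvature scale over the two singular points are $Y_{p,a}$ and $Y_{q,a'}$, where $aq\equiv3\pmod p$ and $a'p\equiv3\pmod q$.
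\item \emph{Rates.} There is $\alpha_{p,q}>1$, depending only on $p/q$, such that
\[
\max_N|\Rm_{g(t)}|=(T-t)^{-\alpha_{p,q}+o(1)},\qquad \max_N|\Ric_{g(t)}|\le \frac C{T-t}.
\]
\end{enumerate}
The closure of the set of exponents $\alpha_{p,q}$ contains an interval with left endpoint $2-\frac1{\sqrt2}$.
\end{theoremx}

\noindent For example, taking $p=q+1$ shows that $Y_{n,3}$ is a generic singularity model for every large $n$ prime to $3$.

\begin{corollary}\label{cor:infinite}
Let $\mathcal D$ be any dense set of metrics on $\CP^2\#\overline{\CP}{}^2$. The blowup limits at the first singular time of the flows starting in $\mathcal D$ include infinitely many orbifold shrinkers and infinitely many smooth steady solitons, no two of which have a common cover up to scaling.
\end{corollary}

\begin{remark}
The second part of \cite[Conjecture 1.1]{KO26} therefore fails, even if ``few'' only means finitely many up to scaling and quotients. All of our models are linearly stable, so they are consistent with the first part once orbifold shrinkers are allowed. We do not prove the first part, and we do not continue the flows past the singular time.
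\end{remark}

\subsubsection{A criterion for genericity}

We normalize the curvature operator to be the identity on the unit sphere, and write $R$ for the scalar curvature. On an oriented four-manifold, set
\[
\bR=W^++\tfrac R{12}\colon\Lambda^+\to\Lambda^+,\qquad \bF=\Rm|_{\Lambda^+}\colon\Lambda^+\to\Lambda^2 .
\]
Thus $\bF$ is the curvature of the bundle $\Lambda^+$, and it carries the same information as $(\Ric,W^+)$.

An orbifold point $z$ is a \emph{Wahl point of order $n$} if its group is conjugate to some $\Gamma_{n,a}$. Since $n\ge3$, this determines an orientation near $z$, which we always use. It also determines a Wahl space $Y_z$. We define
\begin{equation}\label{eq:alpha}
\alpha_g(z)=\tfrac12R(z)-2b(z),\qquad b=\text{the middle eigenvalue of }\bR .
\end{equation}

Let $(Z,\og,f)$ be a complete orbifold with $\Ric+\nabla^2f=\frac12\og$, and set $\rho=(1+f-\min f)^{1/2}$. It is \emph{asymptotically conical} if its blowdowns converge smoothly, away from the vertex, to the cone over a closed three-manifold. Then $|\nabla^j\Rm|\le C_j\rho^{-2-j}$. The operator $L_f=\Delta_f+2\Rm$ has discrete spectrum on the space $L^2_f$ of symmetric $2$-tensors that are square integrable for the weight $e^{-f}$. Let $V_+$ be the sum of its eigenspaces with nonnegative eigenvalue. We call $Z$ \emph{strictly stable} if every element of $V_+$ has the form $\nu\og+\cL_\Xi\og$, where $\nu\in\RR$ and $\Xi$ is a vector field with $\nabla^j\Xi$ bounded for all $j\ge1$.

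\begin{theoremx}\label{thm:B}
Let $(Z,\og,f)$ be a strictly stable, asymptotically conical orbifold shrinker with nonempty singular set. Suppose that each singular point $z$ is a Wahl point with $\alpha_{\og}(z)>1$. Let $M_Z$ be the compact manifold obtained from a large sublevel set of $f$ by replacing a neighborhood of each $z$ with a truncation of $Y_z$.

Then every closed four-manifold $N$ containing $M_Z$ has a nonempty $C^0$-open set of metrics whose Ricci flows have a finite first singular time $T$, and admit points $x_z(t)$ with the following properties as $t\nearrow T$.
\begin{enumerate}
\item $(N,(T-t)^{-1}g(t),x_z(t))$ converges to $(Z,\og,z)$.
\item The curvature $Q_z(t)=|\Rm|(x_z(t),t)$ equals $(T-t)^{-\alpha_{\og}(z)+o(1)}$. Along any sequence of times, $(N,Q_z(t)g(t),x_z(t))$ subconverges smoothly to $Y_z$.
\item $\max_N|\Rm|=\max_zQ_z$ for $t$ near $T$, and $|\Ric|\le C(T-t)^{-1}$ on $N$.
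\end{enumerate}
\end{theoremx}

\begin{question}
Does $S^4$ also have infinitely many generic singularity models, up to quotients? Our singular regions have nonzero intersection form, so they do not embed in $S^4$.
\end{question}

\subsection{Strategy of the proof}

The shrinkers come from the orthotoric ansatz of Apostolov, Calderbank and Gauduchon \cite{ACG06}. Explicit toric solitons of this kind appear in \cite{LT13,Cif24,Wan26}, and we claim no novelty for the local formulas. In Section \ref{sec:shrinkers} we write them in coordinates which include the blowdown soliton. The orbifolds $Z_{p,q}$ collapse along the torus orbits as $p/q\to1$. Their stability then follows from the spectral computation of Naff and Ozuch \cite{NO25a}, and their exponents tend to $2-1/\sqrt2>1$.

The main difficulty is to follow an arbitrary perturbation through a bubble that becomes infinitely small. We fix no gauge there, and assume only that $\bF$ is bounded. Section \ref{sec:bubble} shows that $\bF$ is then almost constant along the neck between the bubble and the orbifold; for Einstein desingularizations, compare \cite[Corollary 8.4]{LO26}. On the bubble, the Bianchi identity and a computation of periods force the limit of the Ricci tensor to be
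\[
\tfrac12\alpha_g(z)\,g_Y+\nabla^2u
\]
for some function $u$. This identity gives the rate at which the bubble shrinks. It also bounds $\bF$ in terms of the orbifold curvature alone, which improves the assumed bound.

Section \ref{sec:orbifold} proves a contraction estimate for orbifold flows near $Z$. As in \cite{KO26}, we use harmonic map heat flow and absorb the nonnegative modes into a change of scale and of identification. We readjust these at each step instead of using a Wa\.zewski argument. Section \ref{sec:box} combines the two estimates into an open set of conditions, the box, to which the flow keeps returning at smaller scales. Section \ref{sec:main} proves Theorem \ref{thm:B}, and Section \ref{sec:other} proves the other results. The standard facts \ref{S1}--\ref{S5} are stated in Appendix \ref{app:standard}.

\section{The Shrinkers and their Weighted Spectrum}\label{sec:shrinkers}

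\subsection{An explicit family}

Let $(c,\kappa)$ be close to $(\sqrt2,0)$, and define $m$ by $\int_{-1}^1(\kappa x^2-2x+m)e^{-c\kappa x}dx=0$. Let $P$ be the quadratic polynomial and $G$ the function such that
\begin{equation}\label{eq:ode}
P'-cP=-\xi^2+2\xi-\kappa m,\qquad G'-c\kappa G=\kappa x^2-2x+m,\qquad G(\pm1)=0 .
\end{equation}
At $(c,\kappa)=(\sqrt2,0)$ we have $G=1-x^2$ and $P=(\xi-1)(\xi+\sqrt2-1)/\sqrt2$. In general, let $\xi_0$ be the root of $P$ near $1$, and put $U=\xi-\kappa x$. For $\xi>\xi_0$ and $|x|<1$, set
\begin{equation}\label{eq:metric}
\og=U\Big(\frac{d\xi^2}{P}+\frac{dx^2}{G}\Big)+\frac PU(d\psi+x\,d\phi)^2+\frac GU(\xi\,d\phi+\kappa\,d\psi)^2 .
\end{equation}
Finally let $\mu_1=\xi+\kappa x$, $\mu_2=\xi x$ and $f=c\mu_1$.

\begin{lemma}\label{lem:soliton}
The metric \eqref{eq:metric} is K\"ahler, and $\Ric+\nabla^2f=\frac12\og$.
\end{lemma}

\begin{proof}
Define $J$ by $Jd\xi=\frac PU(d\psi+x\,d\phi)$ and $Jdx=\frac GU(\xi\,d\phi+\kappa\,d\psi)$. Then
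\[
d\psi=J\Big(\frac{\xi\,d\xi}P-\frac{x\,dx}G\Big),\qquad d\phi=J\Big(\frac{dx}G-\frac{\kappa\,d\xi}P\Big).
\]
So there is a coframe of closed $(1,0)$-forms, and $J$ is integrable. The fundamental form is $d\mu_1\wedge d\psi+d\mu_2\wedge d\phi$. Hence $\og$ is K\"ahler, and $\mu_1,\mu_2$ are potentials of commuting Killing fields. For a function $u(\xi,x)$,
\[
U\Delta_fu=(Pu_\xi)_\xi-cPu_\xi+(Gu_x)_x-c\kappa Gu_x .
\]
By \eqref{eq:ode}, this gives
\begin{equation}\label{eq:mu}
\Delta_f\mu_1=2-\mu_1,\qquad \Delta_f\mu_2=m-\mu_2 .
\end{equation}
Bochner's formula for these potentials reads $\nabla\Delta_f\mu_j=-2(\Ric+\nabla^2f)(\nabla\mu_j)$. The tensor $\Ric+\nabla^2f$ is $J$-invariant, and the $\nabla\mu_j$ span the tangent space over $\CC$. The soliton equation follows.
\end{proof}

The map $(\mu_1,\mu_2)$ is a diffeomorphism from $[\xi_0,\infty)\times[-1,1]$ onto a convex polygonal region with three sides. The sides are the zero sets of the following affine functions of $(\mu_1,\mu_2)$:
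\[
l_0=\frac{2(\xi-\xi_0)(\xi_0-\kappa x)}{P'(\xi_0)},\qquad l_\pm=\frac{2(1\mp x)(\xi\mp\kappa)}{|G'(\pm1)|}.
\]
These are Hamiltonians for the Killing fields
\[
v_0=\frac{2(\xi_0\partial_\psi-\kappa\partial_\phi)}{P'(\xi_0)},\qquad v_\pm=\frac{2(\partial_\psi\mp\partial_\phi)}{|G'(\pm1)|}.
\]
From \eqref{eq:metric}, $|v_j|^2=2l_j+O(l_j^2)$ along the side $l_j=0$. This is the criterion of \cite[Proposition 1]{ACGT04} for smooth extension. Precisely, let $(\vartheta_0,\vartheta_\pm)$ be the angles dual to $(v_0,v_\pm)$. Then $\og$ is smooth in the coordinates $(\sqrt{2l_0}\,e^{i\vartheta_0},\sqrt{2l_\pm}\,e^{i\vartheta_\pm})\in\CC^2$, and it depends smoothly on $(c,\kappa)$ there. We call these the two \emph{vertex charts}. For $(c,\kappa)=(\sqrt2,0)$ we have $v_0=v_++v_-$, and the two charts form the blowdown soliton on $\mathcal O(-1)$.

In general $v_0=\beta_+v_++\beta_-v_-$, where
\[
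\beta_\pm=\frac{(\xi_0\pm\kappa)\,(2\mp(\kappa+m))}{2P'(\xi_0)} .
\]
To first order at $(\sqrt2,0)$, one finds $m=-\frac{1+2\sqrt2}3\kappa$, $\xi_0=1+(c-\sqrt2)$ and $P'(\xi_0)=1$. Hence, to first order,
\[
\beta_\pm=1+(c-\sqrt2)\pm\tfrac{2+\sqrt2}3\,\kappa .
\]
By the inverse function theorem, for $s$ near $1$ there are smooth functions $c(s)$, $\kappa(s)$ for which
\begin{equation}\label{eq:beta}
(\beta_+,\beta_-)=\frac{(s^2,1)}{3s-s^2-1}.
\end{equation}
They satisfy $c'(1)=0$ and $\kappa'(1)\ne0$.

\begin{proposition}\label{prop:Z}
Let $(p,q)$ be admissible, with $s=p/q$ close to $1$. Then \eqref{eq:metric} defines a complete asymptotically conical shrinker on $Z_{p,q}$, whose link is a lens space with fundamental group of order $D$. The tensors $\nabla^j\mu_1$ and $\nabla^j\mu_2$ are bounded for $j\ge2$. The two singular points are Wahl points, with the Wahl spaces listed in Theorem \ref{thm:A}(2). Their exponents are smooth functions of $s$, and
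\begin{equation}\label{eq:exponents}
\alpha_\pm(s)=2-\frac1{\sqrt2}\pm\Big(4+\frac1{\sqrt2}\Big)\kappa(s)+O((s-1)^2).
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:beta}, $Dv_0=p^2v_++q^2v_-$. So $v_0,v_+,v_-$ generate a lattice, by which we divide the $(\psi,\phi)$-plane. The integers $p,q,D$ are pairwise coprime. The result is the toric orbifold $((\CC^2\setminus0)\times\CC)/\CC^*$ with weights $(p^2,q^2,-D)$, which is $Z_{p,q}$.

Under the substitution $\xi\mapsto\lambda\xi$, the metric $\lambda^{-1}\og$ keeps the form \eqref{eq:metric}, with data $(\lambda^{-2}P(\lambda\,\cdot),G,\kappa/\lambda)$. These data and the functions $\mu_j/\lambda$ depend smoothly on $1/\lambda$. At $\lambda=\infty$ the data define a cone. This proves the statements about infinity.

One singular point has group $\frac1{p^2}(q^2,-D)$, and $D\equiv3pq-q^2\pmod{p^2}$. Conjugating the second complex coordinate turns this group into
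\[
\tfrac1{p^2}(q^2,3pq-q^2)=\tfrac1{p^2}(1,pa-1),\qquad aq\equiv3\pmod p .
\]
Since $3\nmid p$, this is a Wahl group, for the orientation opposite to the complex one. The other point is symmetric.

Let $e_{12}$ and $e_{34}$ be the tangent planes of the two invariant curves through a singular point, with sectional curvatures $K_{12}$ and $K_{34}$. The unit K\"ahler form $\omega=(e_{12}+e_{34})/\sqrt2$ satisfies $\langle\Rm\,\omega,\omega\rangle=R/4$. So the form $\omega'=(e_{12}-e_{34})/\sqrt2$ satisfies $\langle\Rm\,\omega',\omega'\rangle=K_{12}+K_{34}-R/4$. It is selfdual for the Wahl orientation. By torus invariance, $\bR$ has a double eigenvalue on the orthogonal complement of $\omega'$, and this eigenvalue is $b$. Since $\operatorname{tr}\bR=R/4$, we get $2b=R/2-K_{12}-K_{34}$, that is,
\[
\alpha=K_{12}+K_{34}.
\]
The two curves are totally geodesic, with Gauss curvatures $-\frac12\partial_x^2(G/U)$ and $-\frac12\partial_\xi^2(P/U)$. Therefore
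\[
\alpha_\pm=-\frac{P''+G''}{2U}+\frac{P'-\kappa G'}{U^2}\qquad\text{at }(\xi,x)=(\xi_0,\pm1).
\]
Up to $O((s-1)^2)$ we have $U=1\mp\kappa$, $P'=1$, $P''=\sqrt2$, $\kappa G'=\mp2\kappa$ and $G''=-2\pm2(1-\sqrt2)\kappa$. This gives \eqref{eq:exponents}.
\end{proof}

\subsection{Weighted spectral analysis}

On any shrinker, $L_f\Ric=\Ric$ and $L_f\nabla^2u=\nabla^2(\Delta_fu+u)$. By \eqref{eq:mu}, the tensors $\nabla^2\mu_1$ and $\nabla^2\mu_2$ lie in the kernel of $L_f$.

Naff and Ozuch proved that the nonnegative eigenvalues of $L_f$ on the blowdown soliton are $1$, $1-1/\sqrt2$ and $0$, with multiplicities $1$, $4$ and $4$; see \cite[Remark 2]{NO25a} and \cite[Section 2]{KO26}. The soliton has no parallel vector field, so we can identify the eigenspaces by counting dimensions. The second consists of the Hessians of the real linear functions on $\CC^2$, which satisfy $\Delta_fu=-u/\sqrt2$. The third consists of the Hessians of the Killing potentials of $U(2)$. Hence the torus-invariant part of $V_+$ is three-dimensional, with basis $\Ric,\nabla^2\mu_1,\nabla^2\mu_2$.

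\begin{proposition}\label{prop:stable}
If $(p,q)$ is admissible and $p/q$ is close enough to $1$, then on $Z_{p,q}$ the space $V_+$ is spanned by $\og$, $\nabla^2\mu_1$ and $\nabla^2\mu_2$. In particular, $Z_{p,q}$ is strictly stable.
\end{proposition}

\begin{proof}
Since $\og=2\Ric+2c\nabla^2\mu_1$, the three tensors lie in $V_+$. They are independent by continuity. Suppose that $\dim V_+\ge4$ along a sequence with $p/q\to1$. Note that $p,q\to\infty$. Normalize $e^{-f}d\Vol$ to have mass one, and choose four orthonormal eigentensors with nonnegative eigenvalues.

The curvature is bounded uniformly along the sequence. So the eigenvalues and the $H^1_f$ norms of the eigentensors are bounded. Integrating $\Delta_ff=2c-f$ against $|h|^2$, and using $|\nabla f|^2\le f+C$, gives
\[
\int f|h|^2e^{-f}\le C\int(|h|^2+|\nabla h|^2)e^{-f}.
\]
Thus no $L^2_f$ mass escapes to infinity. By elliptic estimates, the lifts of the eigentensors to each vertex chart subconverge smoothly.

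These lifts are invariant under the local groups, which we claim become dense in the torus. A character $(k_1,k_2)$ is trivial on $\frac1{p^2}(1,1-pa)$ if and only if $k_1+k_2\equiv pak_2\pmod{p^2}$. If the character is fixed and $p$ is large, this forces $k_1+k_2=0$, then $p\mid k_2$, and so $k_1=k_2=0$. The same holds at the other point, which proves the claim.

Consequently each eigentensor differs from its torus average by $o(1)$ in $L^2_f$. The averages are given by their components in the coordinates $(\xi,x,\psi,\phi)$, so their limits in the two charts agree. We obtain four orthonormal torus-invariant elements of $V_+$ on the blowdown soliton, a contradiction.
\end{proof}

\section{Ricci Flow across a Small Bubble}\label{sec:bubble}

Write $\Box=\partial_t-\Delta$, acting on tensors in Uhlenbeck's gauge. Hamilton's equations for the blocks of the curvature operator \cite{Ham86} have the form
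\begin{equation}\label{eq:blocks}
\Box\bR=\bF*\bF,\qquad \Box\bF=\Rm*\bF,\qquad \Box W^-=\Rm*W^-+\bF*\bF .
\end{equation}
Let $\mathrm v(x,s)=\frac{\pi^2}2s^4/\Vol B(x,s)$. At the vertex of $\RR^4/\Gamma$, this equals $|\Gamma|$.

\begin{definition}\label{def:core}
A point $x$ of a Riemannian four-manifold is a \emph{core} of order $n$, radius $r_0$ and size $\epsilon$ if the following hold. The ball $\overline B(x,r_0)$ is compact and lies in an oriented open set with zero intersection form. Moreover $\max_{\overline B(x,r_0)}|\Rm|=\epsilon^{-2}$, and
\begin{equation}\label{eq:core}
d(x,\cdot)^2|\Rm|<\Lambda^2\ \text{ on }\overline B(x,r_0),\qquad |\mathrm v(x,s)-n^2|<\tfrac12\ \text{ for }\Lambda\epsilon\le s\le r_0 .
\end{equation}
Here $\Lambda=\Lambda(n)\ge2$ is fixed so large that, on every Wahl space of order $n$, the maximum points of $|\Rm|$ satisfy \eqref{eq:core} for all $r_0$, with $\Lambda/2$ and $\frac14$ in place of $\Lambda$ and $\frac12$.
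\end{definition}

The following is the main estimate of the paper. The flows need not be complete, and the endpoints $t_\pm$ may depend on $i$ provided that they converge to distinct limits.

\begin{proposition}\label{prop:bubble}
Let $g_i(t)$, $t\in[t_-,t_+]$, be Ricci flows, and let $t_0\in[t_-,t_+]$. Suppose that $x_i$ is a core of $g_i(t_0)$ of order $n$, radius $r_0$ and size $\epsilon_i\to0$, and that
\[
|\bF|\le A\quad\text{on }B_{t_0}(x_i,r_0)\times[t_-,t_+].
\]
Let $B_i=B_{t_0}(x_i,r_0/4)$, and let $Q_i(t)$ be the maximum of $|\Rm_{g_i(t)}|$ on $\overline B_i$. Then a subsequence of $(B_i,g_i(t))$, $t\in(t_-,t_+]$, converges to a smooth orbifold Ricci flow $(B,g(t))$. Its only singular point is $z=\lim x_i$, and this is a Wahl point of order $n$. For every $t'>t_-$, the following hold uniformly for times in $[t',t_+]$.
\begin{enumerate}
\item The derivatives $\nabla^j\Rm_{g(t)}$ are bounded in terms of $j,n,r_0,A,t_\pm,t'$.
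\item The metrics $Q_i(t)g_i(t)$, pointed at a maximum of the curvature, subconverge smoothly to $Y_z$.
\item $\sup_{B_i}|\bF_{g_i(t)}|\le C_n\sup_B|\Rm_{g(t)}|+o(1)$, where $C_n\ge1$ depends only on $n$.
\item $\log Q_i(t_2)-\log Q_i(t_1)\to\int_{t_1}^{t_2}\alpha_{g(t)}(z)\,dt$.
\end{enumerate}
\end{proposition}

It is essential that $C_n$ does not depend on $A$. Other constants in the proof may depend on $n,r_0,A,t_\pm,t'$. Since $t'$ is arbitrary, we may increase it slightly from one estimate to the next.

\subsection{The geometry at each scale}

The Ricci curvature is bounded. So the metrics $g_i(t)$ are uniformly bi-Lipschitz to $g_i(t_0)$, and they are uniformly noncollapsed on $B_{t_0}(x_i,r_0/3)$.

\begin{lemma}\label{lem:scales}
Let $t_i\in[t_-,t_+]$, $y_i\in B_{t_0}(x_i,r_0/3)$ and $s_i\to0$. A subsequence of $(s_i^{-2}g_i(t_i),y_i)$ converges in the Gromov--Hausdorff sense. If $(\epsilon_i+d(x_i,y_i))/s_i\to\infty$, the limit is $\RR^4$. If this ratio stays bounded, the limit is
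\begin{itemize}
\item a rescaled Wahl space of order $n$, when $\epsilon_i/s_i$ has a positive limit;
\item a flat cone with vertex $\lim x_i$ and group of order $n^2$, when $\epsilon_i/s_i\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
By \ref{S3}, the limit is a Ricci-flat ALE orbifold. It is anti-selfdual because $\bF$ is bounded.

Suppose first that $t_i=t_0$, and use \eqref{eq:core}. In the first case the limit is a smooth flat manifold with Euclidean volume growth, hence $\RR^4$. In the second case it is smooth, and its group at infinity has order $n^2$. The intersection form of an ALE manifold is nondegenerate, and here it vanishes. So $b_2=0$, and \ref{W3} applies. In the third case the groups at $\lim x_i$ and at infinity both have order $n^2$. Equality then holds in the Bishop--Gromov inequality, and the limit is a flat cone.

For general $t_i$, the limit is bi-Lipschitz homeomorphic to the corresponding limit at time $t_0$. It therefore has the same local groups, the same group at infinity and the same $b_2$. The Bishop--Gromov inequality and \ref{W3} give the same conclusions.
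\end{proof}

The lemma applies to every sequence satisfying the hypotheses. Hence the constants that we derive from it by contradiction are uniform. We now drop the index $i$, which is always large.

On $[t',t_+]$ we have $|\Rm|\le C(\epsilon+d(x,\cdot))^{-2}$ on a neighborhood of $\overline B_i$. Otherwise point selection would give a smooth nonflat limit in the first case of the lemma. Shi's estimates and the linear equation for $\bF$ in \eqref{eq:blocks} then give
\begin{equation}\label{eq:rough}
|\nabla^j\Rm|\le C_j(\epsilon+d(x,\cdot))^{-2-j},\qquad |\nabla^j\bF|\le C_j(\epsilon+d(x,\cdot))^{-j}.
\end{equation}
So, for $t_i\ge t'$, the rescaled flows in Lemma \ref{lem:scales} converge smoothly, away from the vertex, to static flows. In particular $Q(t)$ is comparable to $\epsilon^{-2}$.

If $L$ is large, then near every point with $L\epsilon\le d_t(x,\cdot)\le1/L$ the rescaled flow is smoothly close to a static flat cone. Patch the radial functions of these cones by a partition of unity at the parabolic scale. We obtain a smooth function $r$ on spacetime, comparable to $d_t(x,\cdot)$, for which
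\[
\big||\nabla r|-1\big|+|r\Delta r-3|+|r\partial_tr|+r^2|\Rm|
\]
is as small as we wish on the \emph{neck} $\{L\epsilon\le r\le1/L\}$. On $\RR^4$ one has $-\Delta r^{-\beta}=\beta(2-\beta)r^{-\beta-2}$. We may therefore fix $L$ so that on the neck
\begin{equation}\label{eq:barrier}
\Box r^{-\beta}\ge\tfrac25r^{-\beta-2}\quad\text{for }\beta\in\{\tfrac12,\tfrac32,\tfrac74\},\qquad C_0|\Rm|\le\tfrac1{10}r^{-2},
\end{equation}
where $C_0$ is the numerical constant in the next proof.

\subsection{Decay along the neck}

\begin{lemma}\label{lem:neck}
Let $w=\epsilon^{1/2}r^{-3/2}+r^{-1/2}$. On the neck, $|\Rm|\le Cw^2$ and $|\nabla\bF|\le Cw$.
\end{lemma}

\begin{proof}
Note that $1\le w\le C/r$. Suppose that a function $v\ge0$ on the neck satisfies, for $t\ge t'$,
\begin{equation}\label{eq:v}
v\le C/r,\qquad \Box v\le C_0|\Rm|\,v+Cr^{-2}w .
\end{equation}
Then $v\le C'(t-t')^{-1/2}w$ for a large constant $C'$. Indeed, the first inequality in \eqref{eq:v} gives this on both ends of the neck and wherever $t-t'\le10r^2$. On the remaining region, the right-hand side is a supersolution by \eqref{eq:barrier}. So $v\le Cw$ after increasing $t'$.

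We apply this twice. The first application adapts the use of refined Kato inequalities in \cite{BKN89}. The divergence-free algebraic component of $\nabla W^-$ satisfies Kato's inequality with constant $\sqrt{3/5}$ \cite{GL99}. The other component is bounded by $C|\nabla\Ric|$, by the Bianchi identity. With \eqref{eq:rough}, this yields
\[
|\nabla W^-|^2\ge\tfrac32\big|\nabla|W^-|\big|^2-Cr^{-2}.
\]
Where $|W^-|\ge1$, it follows from \eqref{eq:blocks} that
\[
\Box|W^-|\le-\frac{\big|\nabla|W^-|\big|^2}{2|W^-|}+C_0|\Rm||W^-|+Cr^{-2}.
\]
The gradient term is exactly what is needed to pass to the square root. Thus $v=\max(1,|W^-|^{1/2})$ satisfies \eqref{eq:v}, and $|\Rm|\le Cw^2$. Interior estimates give $|\nabla\Rm|\le Cw^2/r\le Cr^{-2}w$.

Next, \eqref{eq:blocks} gives $\Box|\nabla\bF|\le C_0|\Rm||\nabla\bF|+C|\bF||\nabla\Rm|$. So $v=|\nabla\bF|$ satisfies \eqref{eq:v} as well.
\end{proof}

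The function $w$ is integrable in $r$, uniformly in $\epsilon$. Consequently, for $L'\ge L$,
\begin{equation}\label{eq:osc}
|\bF|,\ R\text{ and }b\text{ oscillate by at most }C(L')^{-1/2}\text{ on }\{L'\epsilon\le r\le1/L'\}\text{ at each time.}
\end{equation}

\subsection{The limit orbifold}

By \eqref{eq:rough}, the flows subconverge smoothly away from $z=\lim x_i$. The limit satisfies \eqref{eq:barrier} near $z$, and $|\Rm|\le C/r$ by Lemma \ref{lem:neck}.

We claim that $v_j=|\nabla^j\Rm|$ is $O(r^{-1/2})$ for every $j$. Assume this for smaller indices. Interior estimates give $v_j\le Cr^{-3/2}$, and the evolution equation gives $\Box v_j\le Cr^{-1}v_j+Cr^{-1}$. On a small punctured ball, compare $v_j$ with
\[
C'(t-t')^{-1/2}r^{-1/2}+\varsigma r^{-7/4}
\]
as in Lemma \ref{lem:neck}, and let $\varsigma\searrow0$. This proves the claim. Integrating the bound for $v_{j+1}$ in $r$ shows that every $v_j$ is bounded.

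A punctured ball with bounded curvature and tangent cone $\RR^4/\Gamma$ extends as a $C^{1,1/2}$ orbifold \cite[Section 5]{BKN89}. Since all derivatives of the curvature are bounded, the extension is smooth in harmonic coordinates. Do this at one time. Integrating $\partial_tg=-2\Ric$ shows that the whole flow is smooth in the same chart. This proves Proposition \ref{prop:bubble}(1).

Since $r$ has no critical point, the neck is a product. So the link at $z$ and the link at infinity of the bubble are diffeomorphic as oriented space forms, hence isometric. Thus $z$ is a Wahl point, and Proposition \ref{prop:bubble}(2) follows from Lemma \ref{lem:scales}.

\subsection{The Ricci tensor on the bubble}

Let $t_i\to t$ in $[t',t_+]$, and write $Q_i=Q_i(t_i)$. The flows $\hat g_i(s)=Q_ig_i(t_i+s/Q_i)$, $s\le0$, subconverge to the static flow on $(Y,g_Y)=Y_z$. By \eqref{eq:rough}, the tensors $Q_i\bF_{\hat g_i}$ subconverge smoothly to a bounded tensor $\bF_\infty$. Denote its components by $\bR_\infty$, $\Ric_\infty$ and $R_\infty$.

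\begin{lemma}\label{lem:ric}
At $s=0$ there is a function $u$ on $Y$ such that
\[
\Ric_\infty=\tfrac12\alpha_{g(t)}(z)\,g_Y+\nabla^2u .
\]
Moreover $\sup_Y|\bF_\infty|\le C_n|\bF_{g(t)}|(z)$.
\end{lemma}

\begin{proof}
\textbf{Step 1: $\bR_\infty$ is parallel.} By \eqref{eq:blocks}, $\Box\bR$ is bounded before rescaling. So the components of $\bR_\infty$ in the frame $\omega_j$ of \ref{W2} are bounded ancient solutions of the heat equation on $\widetilde Y$. They are constant, because $\widetilde Y$ is Ricci-flat. Since $n\ge3$, invariance under the deck group gives $\bR_\infty=\operatorname{diag}(b_1,b,b)$. By \eqref{eq:osc}, the constants $b$ and $R_\infty$ equal the corresponding quantities of $g(t)$ at $z$. Thus $\alpha:=\alpha_{g(t)}(z)=R_\infty/2-2b$. Likewise $|\bF_\infty|$ tends to $|\bF_{g(t)}|(z)$ at infinity.

\textbf{Step 2: the forms $\bF_\infty\omega_j$ are exact on $\widetilde Y$.} They are closed by the Bianchi identity. The group $H_2(\widetilde Y)$ is generated by spheres. Over such a sphere, the bundle $\Lambda^+$ of $\hat g_i$ has curvature $O(Q_i^{-1})$. Patching the radial gauges of the two hemispheres gives a global frame with connection form $\vartheta=O(Q_i^{-1})$. In this frame the curvature has integral
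\[
\int(d\vartheta+\vartheta\wedge\vartheta)=O(Q_i^{-2}).
\]
The frames converge to a parallel frame. Multiplying by $Q_i$, we see that all periods vanish.

\textbf{Step 3: the Ricci tensor.} For a symmetric tensor $k$ and a $2$-form $\omega$, write $k\cdot\omega=\omega(k\,\cdot,\cdot)+\omega(\cdot,k\,\cdot)$. For selfdual $\omega$ one has the algebraic identities
\[
g\cdot\omega=2\omega,\qquad \Ric\cdot\omega=\tfrac12R\,\omega+2(\bF\omega-\bR\omega).
\]
Let $k=\Ric_\infty-\frac\alpha2g_Y$. Then
\[
k\cdot\omega_j=2\bF_\infty\omega_j+2(b-\bR_\infty)\omega_j .
\]
The last term vanishes for $j=2,3$, and is a constant multiple of $\omega_1$ for $j=1$. By Step 2 and \ref{W2}, all three forms are exact.

The trace of $k$ is constant, and Lemma \ref{lem:neck} gives $|\nabla k|=O(r^{-3/2})$ on $Y$. So in ALE coordinates $k=k_0+O(r^{-1/2})$, where $k_0$ is constant and invariant under the group at infinity. The Laplacian of $\frac12k_0(y,y)$ is $\operatorname{tr}k+O(r^{-4})$. Cutting this function off and adding a decaying correction, we find $u$ with
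\[
\Delta u=\operatorname{tr}k,\qquad \nabla^2u=k_0+O(r^{-1}),\qquad |\nabla^2u|\le C(n)|k_0| .
\]
The forms $\nabla^2u\cdot\omega_j=\cL_{\nabla u}\omega_j$ are exact. Since $k-\nabla^2u$ is traceless, each form $\beta=(k-\nabla^2u)\cdot\omega_j$ is anti-selfdual, exact and $O(r^{-1/2})$.

Such a form vanishes. It is harmonic, so $\beta=r^{-2}\beta_0+O(r^{-3})$ with $\beta_0$ constant, and $d\beta=0$ forces $\beta_0=0$. The end has finite fundamental group, so $\beta$ has a global primitive which is $O(r^{-2})$. Stokes' theorem then gives $\int|\beta|^2=-\int\beta\wedge\beta=0$.

Hence $k=\nabla^2u$. Finally, $|k_0|$, $|\alpha|$ and $|\bR_\infty|$ are all bounded by a multiple of $|\bF_{g(t)}|(z)$, by Step 1.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bubble}(3) and (4)]
For (3), consider any sequence of points. If they stay at distance $O(\epsilon_i)$ from $x_i$, use Lemma \ref{lem:ric}. If they stay away from $x_i$, use the smooth convergence. In between, $|\bF|\to|\bF_{g(t)}|(z)$ by \eqref{eq:osc}.

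For (4), Lemma \ref{lem:ric} says that the tensors $Q_i\,\partial_tg_i(t_i)$ converge smoothly to $-\alpha g_Y-\cL_{\nabla u}g_Y$. Hence, at the maximum points of the curvature,
\[
\partial_t\log|\Rm_{g_i}|\longrightarrow\alpha-\langle\nabla u,\nabla\log|\Rm_{g_Y}|\rangle=\alpha .
\]
The sequence $t_i$ was arbitrary. So the derivative of the Lipschitz function $\log Q_i$ converges uniformly to $\alpha_{g(t)}(z)$.
\end{proof}

\subsection{Degenerating sequences of closed flows}

Call $r_1$ a \emph{good radius} at a Wahl point $z$ of order $n$ if $\exp_z$ is an orbifold chart on $B(z,2r_1)$, $r_1^2|\Rm|<1$ there, and $|\mathrm v(z,s)-n^2|<\frac14$ for $s\le r_1$. All small radii are good.

\begin{lemma}\label{lem:recover}
In Proposition \ref{prop:bubble}, suppose that the convergence at a time $t>t_-$ extends to $B(z,2r_1)$, where $r_1$ is a good radius for $g(t)$. Then, for large $i$, the maximum points of $|\Rm_{g_i(t)}|$ in $B_i$ are cores of order $n$, radius $r_1$ and size $Q_i(t)^{-1/2}$.
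\end{lemma}

\begin{proof}
A sequence of points or radii violating \eqref{eq:core} would have a limit in $Y_z$, in a flat cone with group of order $n^2$, or in the orbifold. In each case \eqref{eq:core} holds in the limit with room to spare. Since the neck is a product, the ball of radius $r_1$ lies in a copy of $Y_z$, whose intersection form is zero.
\end{proof}

Let $c_0$ be the constant of \ref{S4}.

\begin{definition}\label{def:deg}
A sequence of closed Ricci flows $g_i$ \emph{degenerates} at time $t_0$ to a complete orbifold $(X,g)$ if the following hold.
\begin{itemize}
\item $g_i(t_0)$ converges to $g$, and $|\Rm_{g_i(t_0)}|\le c_0$ outside a ball of fixed radius about the base point.
\item Each singular point of $X$ is the limit of cores $x_i$ of fixed order and radius $r_1$, with sizes tending to $0$. On $B_{t_0}(x_i,r_1)$, the flow is defined or can be extended on a fixed interval $[t_-,t_0]$, $t_-<t_0$, with $\bF$ uniformly bounded.
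\end{itemize}
\end{definition}

\begin{corollary}\label{cor:follow}
Suppose that $g_i$ degenerates to $(X,g)$ at time $t_0$, and that the Ricci flow $g(t)$ starting from $g$ has bounded curvature on $[t_0,t_1]$, with $t_1\le t_0+2$. Then, for large $i$, the flows $g_i$ exist on $[t_0,t_1]$ with uniformly bounded Ricci curvature, and they converge to $g(t)$. Proposition \ref{prop:bubble} applies on $[t_-,t_1]$ at each singular point. Moreover $|\Rm_{g_i(t)}|\le2c_0$ outside a ball of fixed radius.
\end{corollary}

\begin{proof}
Let $K$ bound the curvature of $g(t)$. Choose $A'$ larger than $4c_0$, than $2C_nK$ for each order $n$ which occurs, and than the bounds at the initial times. Let $t_i\le t_1$ be the largest time up to which $|\bF|\le A'$ on the balls $B_{t_0}(x_i,r_1/4)$ and $|\Rm|\le A'$ elsewhere. By \ref{S2}, the flow $g_i$ continues past $t_i$.

By Proposition \ref{prop:bubble} and \ref{S1}, the flows on $[t_0,t_i]$ subconverge to a smooth complete orbifold flow with bounded curvature. By uniqueness, it is $g(t)$. The bounds defining $t_i$ now hold with $A'/2+o(1)$. This follows from Proposition \ref{prop:bubble}(3) on the small balls, from \ref{S4} far away, and from smooth convergence in between. Hence $t_i=t_1$ for large $i$.
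\end{proof}

\section{The Orbifold Flow near the Shrinker}\label{sec:orbifold}

From now until the end of Section \ref{sec:main}, $Z$ is as in Theorem \ref{thm:B}. Its Ricci flow is $\og(t)=-t\,\varphi_t^*\og$ for $t<0$, where $\varphi_t$ is generated by $-t^{-1}\nabla f$ and $\varphi_{-1}=\mathrm{id}$. Write $|h|_{10}=\sum_{j\le10}|\nabla^jh|$, computed with $\og$.

\begin{definition}
A complete orbifold $(X,g)$ is \emph{$\delta$-close} to $Z$ if there is an embedding $\Phi\colon\{\rho\le\delta^{-1/2}\}\to X$ such that $|\Phi^*g-\og|_{10}<\delta\rho$. Outside the image of $\Phi$, we require that $X$ be smooth and that $|\Rm|\le c_0$.
\end{definition}

\begin{lemma}\label{lem:soft}
Let $0<\theta<1$, and let $g_i(-1)$ be $\delta_i$-close to $Z$, with $\delta_i\to0$. For large $i$, the flows $g_i(t)$ have uniformly bounded curvature on $[-1,-\theta]$. Moreover $\Phi_i^*g_i(t)-\og(t)\to0$, uniformly in $C^6$ on $\{\rho\le\frac12\delta_i^{-1/2}\}$, and smoothly on compact subsets of $Z\times(-1,-\theta]$.
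\end{lemma}

\begin{proof}
Let $K>\max(4c_0,2\sup|\Rm_{\og(-\theta)}|)$. As long as $|\Rm|\le K$, the flows converge to $\og(t)$ on compact sets by \ref{S1}, and $|\Rm|\le2c_0$ far away by \ref{S4}. So the bound $K$ is never reached. Along points of $\{\rho\le\frac12\delta_i^{-1/2}\}$ which tend to infinity, both flows converge to the static flow on $\RR^4$. This gives the uniformity.
\end{proof}

\begin{lemma}\label{lem:linear}
There are $C,\gamma>0$ with the following property. Let $k$ solve $\partial_\tau k=L_fk$ on $Z\times(0,\tau_1]$, with $\tau_1\ge1$. Suppose that $|k|/\rho$ is bounded, and is at most $2$ for $\tau$ near $0$. Then $k(\tau_1)=v+e$, with $v\in V_+$ and $|e|_{10}\le Ce^{-\gamma\tau_1}\rho$.
\end{lemma}

\begin{proof}
Let $e(\tau)$ be the $L^2_f$ projection of $k(\tau)$ to $V_+^\perp$. It solves the same equation. Since $V_+$ consists of bounded tensors, $|e|\le C\rho$ for $\tau$ near $0$, and hence for $\tau\le1$ by the maximum principle.

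Choose $\gamma\le\frac14$ smaller than the spectral gap. Then $\|e\|_{L^2_f}\le Ce^{-\gamma\tau}$, and the same decay holds pointwise on any fixed compact set. We have
\[
(\partial_\tau-\Delta_f)|e|\le C\rho^{-2}|e|,\qquad \Delta_f\rho\le-\rho/2+C/\rho .
\]
So $e^{-\gamma\tau}\rho$ is a supersolution outside a fixed compact set, and $|e|\le Ce^{-\gamma\tau}\rho$ everywhere. The derivative bounds follow from interior estimates, after removing the drift by the flow of $\nabla f$.
\end{proof}

\begin{proposition}\label{prop:contract}
There are $\theta\in(0,\frac14)$ and $\delta_0>0$ with the following property. If $g(-1)$ is $\delta$-close to $Z$ with $\delta\le\delta_0$, then its flow has bounded curvature on $[-1,-\theta]$, and $\lambda^{-1}g(-\theta)$ is $\delta/2$-close to $Z$ for some $\lambda\in[\theta/2,2\theta]$. One can take $\lambda\to\theta$ as $\delta\to0$.
\end{proposition}

\begin{proof}
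Below, $C$ is independent of $\theta$, while $C_\theta$ may depend on it. It suffices to prove the conclusion for a subsequence of any sequence with $\delta\to0$. We omit the index and the embedding, and write $S=\delta^{-1/2}$.

\textbf{Step 1: the gauge.} Interpolate between $g(t)$ on $\{\rho\le S/3\}$ and $\og(t)$ on $\{\rho\ge S/2\}$ to obtain metrics $g'(t)$ on $Z$. By Lemma \ref{lem:soft}, $g'(t)\to\og(t)$ uniformly in $C^6$. Consider the harmonic map heat flow $\Psi_t\colon(Z,g'(t))\to(Z,\og(t))$ with $\Psi_{-1}=\mathrm{id}$. The geometry is bounded, and the identity solves the limit equation. By the implicit function theorem in parabolic H\"older spaces, $\Psi_t$ exists on $[-1,-\theta]$ and tends to the identity uniformly in $C^2$.

The tensor $h=(\Psi_t)_*g'(t)-\og(t)$ tends to $0$ uniformly, and it solves the Ricci--DeTurck equation on $\{\rho\le S/4\}$. As in \cite[Section 4.1]{KO26},
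\[
\big(\partial_t-(\og(t)+h)^{ab}\nabla_a\nabla_b\big)|h|^2\le C|\Rm_{\og(t)}||h|^2\le C_\theta\rho^{-2}|h|^2 .
\]
With respect to $\og(t)$, we have $|\nabla\rho|+\rho|\nabla^2\rho|\le C_\theta$. So for $K=K(\theta)$ large, the function
\[
\delta^2\rho^2+e^{K(t+1)}\big(\delta^2+e^{\rho-S/4}\big)
\]
is a supersolution. It dominates $|h|^2$ on the parabolic boundary. Hence
\begin{equation}\label{eq:hbound}
|h|^2\le\delta^2\big(\rho^2+2e^{K(t+1)}\big)\qquad\text{on }\{\rho\le S/8\}.
\end{equation}

\textbf{Step 2: linearization.} Let $\tau=-\log(-t)$ and $\tilde h=e^\tau(\varphi_t)_*h$. By \eqref{eq:hbound} and interior estimates, $\tilde h/\delta$ subconverges locally smoothly to a tensor $k$ as in Lemma \ref{lem:linear}. At the final time, therefore,
\[
\tilde h/\delta\to\nu\og+\cL_\Xi\og+e,\qquad |e|_{10}\le C\theta^\gamma\rho .
\]
We also have $\rho\circ\varphi_{-\theta}^{-1}\le\sqrt\theta\rho+C$. If $\theta$ is small, then \eqref{eq:hbound} and interior estimates at scale $\sqrt\theta$ give, at the final time,
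\[
|\tilde h|_{10}\le\delta\,(C\sqrt\theta\,\rho+C_\theta)\qquad\text{on }\{\rho\le3S\}.
\]

\textbf{Step 3: change of scale and identification.} Let $\chi$ be the time-$\delta$ flow of $-\Xi$, and let $g''=(1+\delta\nu)^{-1}\chi^*(\og+\tilde h)$. On $\{\rho\le2S\}$, this is a pullback of $\lambda^{-1}g(-\theta)$ with $\lambda=(1+\delta\nu)\theta$. By Step 2,
\[
(g''-\og)/\delta\to e\ \text{ locally smoothly},\qquad |g''-\og|_{10}\le\delta\,(C\sqrt\theta\,\rho+C')\ \text{ on }\{\rho\le2S\},
\]
where $C'$ does not depend on the index. Fix $\theta$ so that $C\theta^\gamma$ and $C\sqrt\theta$ are at most $\frac14$. The second estimate gives $|g''-\og|_{10}<\delta\rho/2$ where $\rho>4C'$, and the first gives it on the remaining compact set. Outside the new chart, \ref{S4} gives $|\Rm_{g(-\theta)}|\le2c_0$. After rescaling, this is at most $c_0$.
\end{proof}

Iterating Proposition \ref{prop:contract} gives the following.

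\begin{corollary}\label{cor:iterate}
Let $g(-1)$ be $\delta_0$-close to $Z$. There are scales $\sigma_k$ and times $t_k\le1$ with
\[
\sigma_0=1,\quad t_0=-1,\quad t_{k+1}=t_k+(1-\theta)\sigma_k^2,\quad \theta/2\le\sigma_{k+1}^2/\sigma_k^2\le2\theta,
\]
such that $\sigma_k^{-2}g(t_k)$ is $2^{-k}\delta_0$-close to $Z$. The flow first becomes singular at $\lim t_k$, and its Ricci curvature is unbounded there. For each singular point $z$,
\begin{equation}\label{eq:gain}
\sigma_k^2\exp\int_{-1}^{t_k+\frac34\sigma_k^2}\alpha_{g(t)}(z)\,dt\longrightarrow\infty .
\end{equation}
\end{corollary}

\begin{proof}
Only \eqref{eq:gain} needs proof. By Lemma \ref{lem:soft}, the integral over $[t_k,t_{k+1}]$ tends to $\alpha_{\og}(z)\log(1/\theta)$, and the integral over $[t_k,t_k+\frac34\sigma_k^2]$ stays bounded. Meanwhile $\sigma_{k+1}^2/\sigma_k^2\to\theta$. The claim follows because $\alpha_{\og}(z)>1$.
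\end{proof}

\section{The Box}\label{sec:box}

Fix $r_0$ so small that the balls $B(z,4r_0)\subset Z$ are disjoint, and that $r_0$ is a good radius at each singular point for all metrics near $\og$. Let $n_z$ be the order of $z$, and set
\[
A=2\max_zC_{n_z}\cdot\sup_Z|\Rm_{\og}|,\qquad Z_\eta=\{\rho\le1/\eta\}\setminus\bigcup_zB(z,\eta).
\]
We take $\delta_0$ and $\eta<r_0/100$ so small that $|\Rm_{\og(t)}|<c_0/2$ for $t\in[-2,-1]$ wherever $\rho\ge\min(\delta_0^{-1/2},1/\eta)$.

\begin{definition}[Box $\fB(\epsilon)$]
A closed Ricci flow $(N,g(t))$, $t\in[-2,-1]$, lies in $\fB(\epsilon)$ if there are an embedding $\Phi\colon Z_\eta\to N$ and points $x_z\in N$ with the following properties. Balls and distances refer to $g(-1)$.
\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} $\|\Phi^*g(t)-\og(t)\|_{C^2(Z_\eta)}<\eta$ for $t\in[-2,-1]$.
\item\label{B2} $x_z$ is a core of $g(-1)$ of order $n_z$, radius $r_0$ and size less than $\epsilon$. Its distance to $\Phi(\partial B(z,\eta))$ is less than $2\eta$, and $|\bF|<A$ on $\overline B(x_z,r_0)\times[-2,-1]$.
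\item\label{B3} $|\Rm|<c_0$ on the closure of $N\setminus\big(\Phi(Z_\eta)\cup\bigcup_zB(x_z,r_0/8)\big)$ for $t\in[-2,-1]$.
\end{enumerate}
A flow lies in $\fB(\epsilon)$ \emph{at time $t$ and scale $\sigma$} if $s\mapsto\sigma^{-2}g(t+\sigma^2(s+1))$ lies in $\fB(\epsilon)$.
\end{definition}

These are strict inequalities on compact sets. So $\fB(\epsilon)$ is open under smooth perturbations of the flow.

\begin{lemma}\label{lem:boxlimit}
If $\eta$ is small enough, then every sequence of flows in $\fB(\epsilon_i)$, with $\epsilon_i\to0$, has a subsequence which degenerates at time $-1$ to an orbifold $\delta_0$-close to $Z$.
\end{lemma}

\begin{proof}
Outside the balls $B(x_z,r_0/8)$, the curvature is bounded by \ref{B1} and \ref{B3}. Proposition \ref{prop:bubble} applies inside. So a subsequence degenerates to a complete orbifold $X_\eta$. All derivatives of its curvature are bounded independently of $\eta$, by Proposition \ref{prop:bubble}(1) and Shi's estimates.

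Now let $\eta\to0$. Any sequence of such orbifolds subconverges smoothly to a complete orbifold $X_0$. By \ref{B1}, the regular part of $Z$ embeds isometrically in $X_0$ as an open set. Its boundary is finite, and a finite set does not disconnect $X_0$. Hence $X_0=Z$, and $X_\eta$ has the required chart when $\eta$ is small. The curvature bound outside the chart follows from \ref{B1} and \ref{B3}.
\end{proof}

We fix such an $\eta$.

\subsection{Entering the box}

\begin{lemma}\label{lem:enter}
There is $\delta_1>0$ with the following property. Suppose that closed flows $g_i$ degenerate at time $-1$ to an orbifold $\delta_1$-close to $Z$. Then, for every $\epsilon>0$ and all large $i$, they lie in $\fB(\epsilon)$ at time $-\frac14$ and scale $\frac12$. The same holds with any smaller $\delta_1$.
\end{lemma}

\begin{proof}
Let $g(t)$ be the flow of the limit. Note that $4\og(s/4)=\varphi_{-1/4}^*\og(s)$. By Lemma \ref{lem:soft}, if $\delta_1$ is small, then $4g(s/4)$ is, in a suitable chart, as close as we wish to $\og(s)$ for $s\in[-2,-1]$, on a set as large as we wish. Outside this set its curvature is at most $c_0/2$, by \ref{S4}.

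Corollary \ref{cor:follow} now gives \ref{B1} and \ref{B3} for large $i$. Lemma \ref{lem:recover} provides the cores, and their sizes tend to $0$. The bound $|\bF|<A$ follows from Proposition \ref{prop:bubble}(3) and the choice of $A$.
\end{proof}

\subsection{The flow returns to the box}

\begin{proposition}\label{prop:return}
There are $\epsilon_0,K_0>0$ with the following property. Suppose that a closed flow lies in $\fB(\epsilon)$ at time $t$ and scale $\sigma$, with $\epsilon\le\epsilon_0$. Then it extends to a time $t'$ at which it lies in $\fB(\epsilon/2)$ at a scale $\sigma'$, where
\[
\sigma/K_0\le\sigma'\le\sigma/2,\qquad \tfrac12\sigma^2\le t'-t\le2\sigma^2,\qquad |\Ric|\le K_0\sigma^{-2}\ \text{ on }N\times[t,t'] .
\]
\end{proposition}

\begin{proof}
We may assume that $t=-1$ and $\sigma=1$. Suppose that there are counterexamples $g_i$ with $\epsilon_i\to0$ and $K_0=i$. By Lemma \ref{lem:boxlimit}, a subsequence degenerates to an orbifold $\delta_0$-close to $Z$. Apply Corollary \ref{cor:iterate} to it. Choose $k\ge1$ such that $2^{-k}\delta_0\le\delta_1$, and such that the quantity in \eqref{eq:gain} exceeds $16$ for every $z$. Set $t'=t_k+\frac34\sigma_k^2$ and $\sigma'=\sigma_k/2$.

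By Corollary \ref{cor:follow}, the flows $g_i$ exist up to $t'$ with uniformly bounded Ricci curvature. By the same corollary and Lemma \ref{lem:recover}, their rescalings by $\sigma_k^{-2}$ degenerate at time $t_k$. Here we use $2\sigma_k^2\le1$ for the curvature bound far away. So Lemma \ref{lem:enter} places $g_i$ in the box at time $t'$ and scale $\sigma'$.

The old core over $z$ has size $Q_i(-1)^{-1/2}$, and the new one has size $(\sigma'^2Q_i(t'))^{-1/2}$. By Proposition \ref{prop:bubble}(4) and the choice of $k$,
\[
\lim_{i\to\infty}\sigma'^2Q_i(t')/Q_i(-1)>4 .
\]
The sizes are therefore at least halved for large $i$. This is a contradiction.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{thm:B}]
\textbf{Step 1: a flow in the box.} In $M_Z\subset N$, replace the truncated Wahl spaces by cones. The resulting closed orbifold $X$ contains a sublevel set of $f$. Put the metric $\og$ on a very large sublevel set. Extend it over the rest of $X$ by a large multiple of a fixed metric which is conical near the boundary. Since $Z$ is asymptotically conical, we obtain a metric which is $\delta_1$-close to $Z$, with $|\Rm|<c_0$ outside the chart.

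Next, make this metric flat on the balls of radius $s$ about the singular points, by a cutoff in normal coordinates. The change tends to $0$ in $C^0$ with $s$. Start the Ricci flow from the new metric at a time $t_0<-1$. By \ref{S5}, if $t_0$ is close to $-1$ and $s$ is then chosen small, the flow is $\delta_1$-close to $Z$ at time $-1$.

Finally, replace each flat ball by a ball in $(Y_z,\epsilon_i^2g_Y)$ with $\epsilon_i\to0$, interpolating between the radii $s/2$ and $s$. This gives metrics $g_i(t_0)$ on $N$. They are Ricci-flat on the balls of radius $s/4$, so on these balls their flows extend smoothly to earlier times as static flows. Hence the $g_i$ degenerate at time $t_0$ in the sense of Definition \ref{def:deg}. By Corollary \ref{cor:follow} and Lemma \ref{lem:recover}, they also degenerate at time $-1$. By Lemma \ref{lem:enter}, some $g_i$ lies in $\fB(\epsilon_0)$ at time $-\frac14$ and scale $\frac12$.

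The box is open and invariant under diffeomorphisms. By \ref{S5}, the same holds for all initial metrics in a $C^0$-neighborhood of $g_i(t_0)$. Let $g(t)$ be any of these flows.

\textbf{Step 2: the singular time.} Proposition \ref{prop:return} gives times $T_j$ and scales $\varsigma_j$ at which $g$ lies in $\fB(2^{-j}\epsilon_0)$. The $T_j$ increase to a finite limit $T$, with $\frac12\varsigma_j^2\le T-T_j\le3\varsigma_j^2$. The flow is smooth before $T$, and its curvature is unbounded as $t\nearrow T$. The same proposition gives $|\Ric|\le C(T-t)^{-1}$.

For $t\in[T_j,T_{j+1})$, let $x_z(t)$ be a maximum point of $|\Rm_{g(t)}|$ in the $g(T_j)$-ball of radius $\varsigma_jr_0/4$ about the core over $z$.

\textbf{Step 3: the tangent flow.} Let $\lambda_i\searrow0$, and consider the flows $\lambda_i^{-1}g(T+\lambda_is)$ for $s<0$. Along a subsequence, the rescaled times $T_j$ converge to times $s_l$, $l\in\ZZ$, which tend to $-\infty$ and to $0$ as $l\to\mp\infty$. By Lemma \ref{lem:boxlimit}, at each $s_l$ the flows degenerate, after a rescaling comparable to $|s_l|^{-1}$, to an orbifold $\delta_0$-close to $Z$.

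The flow of this orbifold has bounded curvature on $[s_l,s_{l+1}]$. Otherwise Corollaries \ref{cor:iterate} and \ref{cor:follow} would contradict the Ricci bound of Step 2. So, by Corollary \ref{cor:follow}, the flows converge to a complete orbifold flow $g_\infty(s)$ on $(-\infty,0)$, which becomes singular at $s=0$.

Fix $s_*<0$, and apply Corollary \ref{cor:iterate} starting from $s_l$. The resulting times converge to the singular time $0$, with bounded ratios. So one of them lies in $[Cs_*,s_*]$, where $C$ depends only on $\theta$, and its index $k$ tends to infinity as $l\to-\infty$. At that time a rescaling of $g_\infty$ is $2^{-k}\delta_0$-close to $Z$. In the limit, some slice of $g_\infty$ at a time in $[Cs_*,s_*]$ is homothetic to $Z$. By uniqueness the flow is self-similar from then on, and its singular time is $0$. Since $s_*$ was arbitrary, $g_\infty(s)$ is isometric to $-s\,\og$ for all $s<0$. The sequence $\lambda_i$ was also arbitrary, so this proves (1).

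\textbf{Step 4: the bubbles.} Proposition \ref{prop:bubble} applies to the sequences of Step 3. Part (2) gives the convergence to $Y_z$. Part (4) gives
\[
\log Q_z(T-\lambda e^{-\tau})-\log Q_z(T-\lambda)\longrightarrow\tau\,\alpha_{\og}(z)\qquad\text{as }\lambda\searrow0,
\]
uniformly for $\tau\in[0,1]$. Summing over scales proves (2). Away from the cores, Corollary \ref{cor:follow} bounds $(T-t)|\Rm|$. This proves (3).
\end{proof}

\section{Proofs of the other results}\label{sec:other}

It remains to embed all the singular regions in one manifold. We use five-dimensional thickenings, as in \cite{AC65}.

\begin{lemma}\label{lem:double}
Let $M=M_Z$ for $Z=Z_{p,q}$. The double of $M$ is diffeomorphic to $\CP^2\#\overline{\CP}{}^2$.
\end{lemma}

\begin{proof}
In the model \ref{W1}, the function $w^n$ fibers $Y_{n,a}$ over $\CC$ by annuli. There is a multiple fiber over $0$, and a single nodal fiber over $1$. So a truncation of $Y_{n,a}$ consists of a neighborhood $S^1\times B^3$ of the multiple fiber and one $2$-handle. This handle is attached along a curve which represents $n$ times the generator of $\pi_1(S^1\times B^3)$. The two boundary circles of the multiple fiber represent the generator. They are the two coordinate circles of $S^3/\Gamma_{n,a}$.

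A sublevel set of $f$ in $Z_{p,q}$ consists of two cones joined by $S^1\times[0,1]\times B^2$, which is attached along one coordinate circle in each link. This piece is a $1$-handle together with a $2$-handle. Hence $M$ is a handlebody with handles of index at most $2$, and its presentation is
\[
\langle y_1,y_2\mid y_1^p,\ y_2^q,\ y_1y_2^{\pm1}\rangle .
\]

In $M\times[0,1]$, homotopic attaching circles are isotopic. Cancel $y_2$ against the third relator. Since $p$ and $q$ are coprime, handle slides following Euclid's algorithm turn the two remaining relators into $y_1$ and the trivial word. After one more cancellation, $M\times[0,1]$ is $B^5$ with a single $2$-handle. Its boundary, which is the double of $M$, is therefore an $S^2$-bundle over $S^2$.

We also see that $M$ is simply connected with $H_2(M)=\ZZ$. A generator has self-intersection $\pm|H_1(\partial M)|=\pm D$. Since $D$ is odd, the bundle is the nontrivial one.
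\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Choose $s_0$ so that Propositions \ref{prop:Z} and \ref{prop:stable} hold for $p/q<s_0$, and so that $\alpha_\pm(s)>1$ for $1\le s<s_0$. This is possible by \eqref{eq:exponents}. By Lemma \ref{lem:double}, $M_Z$ embeds in the complement of a ball in $\CP^2\#\overline{\CP}{}^2$, hence in $N$. Theorem \ref{thm:B} gives (1)--(3), with $\alpha_{p,q}=\max_\pm\alpha_\pm(p/q)$.

The function $\max_\pm\alpha_\pm(s)$ is continuous and equals $2-1/\sqrt2$ at $s=1$. It is strictly larger for $s>1$ close to $1$, because $\kappa'(1)\ne0$. Admissible ratios are dense in $(1,s_0)$, since they include the ratios of large primes. The last statement of the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:infinite}]
A dense set meets every $\mathcal U_{p,q}$, and there are infinitely many admissible pairs with $p/q<s_0$. The orbifolds $Z_{p,q}$ are their own universal covers, and they are distinguished by their local groups. The universal cover of $Y_{p,a}$ has Euler characteristic $p$, which takes infinitely many values.
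\end{proof}

\appendix

\section{Constant Dependence}

The constant $c_0$ is universal, and $\Lambda$ and $C_n$ depend only on $n$. Once $Z$ is fixed, the other constants are chosen in the following order.
\begin{enumerate}
\item $\gamma$, then $\theta$, then $\delta_0$, in Section \ref{sec:orbifold}.
\item $r_0$ and $A$, at the start of Section \ref{sec:box}.
\item $\eta$, in Lemma \ref{lem:boxlimit}. It depends on $\delta_0$, $r_0$ and $A$.
\item $\delta_1$, in Lemma \ref{lem:enter}. It depends on $\eta$.
\item $\epsilon_0$ and $K_0$, in Proposition \ref{prop:return}.
\end{enumerate}
None of these needs to be uniform in $(p,q)$. The limit $p/q\to1$ is used only in Section \ref{sec:shrinkers}.

\section{Standard facts}\label{app:standard}

The proofs of \ref{S1} and \ref{S5} carry over to orbifolds with isolated singularities by working in uniformizing charts; see \cite{Lu01,KL14}.

\begin{enumerate}[label=(S\arabic*)]
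\item\label{S1} A complete metric with bounded curvature has a unique Ricci flow with bounded curvature, and this flow continues as long as the curvature stays bounded \cite{Shi89,CZ06}. Shi's derivative estimates and Hamilton's compactness theorem \cite{Ham95} hold.
\item\label{S2} A Ricci flow on a closed manifold continues as long as its Ricci curvature stays bounded \cite{Ses05}.
\item\label{S3} Consider pointed four-manifolds with $|\Ric|\to0$ and a uniform lower bound on volume ratios, on relatively compact balls whose radii tend to infinity. A subsequence converges to a Ricci-flat ALE orbifold, possibly flat. Away from the singular points, the convergence holds in $C^{1,1/2}$ and weakly in $W^{2,2}$ \cite{And89,BKN89,CN15}.
\item\label{S4} There is $c_0>0$ such that for every $K$ there is $d$ with the following property. Let $B_{t_0}(y,d)$ be relatively compact, and let $t_1\le t_0+2$. If $|\Rm|\le c_0$ on this ball at time $t_0$, and $|\Rm|\le K$ on it during $[t_0,t_1]$, then $|\Rm|(y,t)\le2c_0$ for $t\in[t_0,t_1]$.

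To see this, recall that $\Box|\Rm|\le C|\Rm|^2$. Choose $c_0$ so that the solution of $u'=Cu^2$ with $u(t_0)=c_0$ stays below $\frac32c_0$ for time $2$. Then $(|\Rm|-u)_+$ is a bounded subsolution of a linear equation, and it vanishes initially. An exponential barrier in the distance to $y$ makes it small at $y$.
\item\label{S5} Let $g(t)$, $t\in[0,t_1]$, be a closed Ricci flow, and let smooth metrics $g_i$ converge to $g(0)$ in $C^0$. For large $i$ their flows exist on $[0,t_1]$. After pullback by diffeomorphisms, they converge smoothly to $g(t)$ on compact subintervals of $(0,t_1]$ \cite{Sim02,KoL12}.
\end{enumerate}

\end{document}
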